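\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title[Global vectorial minimizers with a linear datum at infinity]
{Rigidity and non-rigidity of global vectorial minimizers with a linear datum at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global minimizers of the vectorial Bernoulli functional which have a linear blow-down $Ax$, with no finite energy assumption. If $A$ has full rank, they are affine or coincide with the ellipsoidal solutions of Siclari and Velichkov. In the plane we classify all global minimizers with linear growth: they are affine or gradients of solutions of the obstacle problem. We show that this classification is false in every dimension $d\ge7$. We also prove, in any dimension, that linear blow-downs and blow-ups are unique, and that the two-phase singular set is locally contained in $C^1$ manifolds.
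\end{abstract}

\maketitle

\section{Introduction}

Let $k\ge d\ge2$ and $\La>0$. For an open set $D\subset\R^d$ and a map $U:D\to\R^k$ we put
\[
J_\La(U,D):=\int_D|\nabla U|^2\,dx+\La|\Omega_U\cap D|,\qquad \Omega_U:=\{U\neq0\},\qquad K_U:=\{U=0\}.
\]
We call $U$ a \emph{minimizer} in $D$ if no perturbation in $H^1_0(D,\R^k)$ lowers $J_\La$, and a \emph{global minimizer} if it is a minimizer in every ball of $\R^d$. The condition $k\geq d$ is no restriction, since zero components can be added to a minimizer.

For $A\in\R^{k,d}$ let $\|A\|_*:=\Tr\sqrt{A^TA}$. When $\rk A=d$, Siclari and Velichkov \cite[Theorems 1.1 and 1.2]{SV} proved that
\begin{equation}\label{e:SV}
\min\left\{\int_{\R^d}|\nabla V|^2\,dx:\ V\in D^{1,2}(\R^d,\R^k),\ |\{V=Ax\}|=1\right\}=\|A\|_*^2,
\end{equation}
that the minimizer $V_A$ is unique, and that $\{V_A=Ax\}$ is the closure of an ellipsoid $E_A$. Here $D^{1,2}$ consists of the maps with gradient in $L^2$ which belong to $L^{2^*}$, or to $L^{2,\infty}$ if $d=2$. The map $Ax-V_A$ is a global minimizer for $\La=\|A\|_*^2$. Thus their theorem is a rigidity result for decaying, finite energy perturbations of an injective linear map, with zero set of finite measure. In this paper we remove these hypotheses and keep only the behaviour at infinity.

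\begin{definition}
A global minimizer $U$ has \emph{linear datum} $A\in\R^{k,d}\setminus\{0\}$ if $R_n^{-1}U(R_nx)\to Ax$ locally uniformly for some sequence $R_n\to+\infty$.
\end{definition}

\begin{theorem}\label{t:1}
Let $U$ be a global minimizer of $J_\La$ in $\R^d$ with linear datum $A$, of any rank. Then:
\begin{enumerate}[\rm(i)]
\item the datum is unique, and $U(x)=Ax+o(|x|)$ as $|x|\to+\infty$;
\item if $\|A\|_*\ne\sqrt\La$, then $\|A\|_*>\sqrt\La$ and $U$ is affine;
\item if $U$ is not affine, then $\rk A=d$ if and only if $|K_U|<+\infty$, and in this case there are $x_0\in\R^d$ and $\lambda>0$ such that
\[
U(x_0+\lambda x)=\lambda\big(Ax-V_A(x)\big)\quad\text{for every }x\in\R^d.
\]
\end{enumerate}
\end{theorem}

When $\rk A<d$ there are further solutions. To describe them we need one more definition.\medskip

\noindent\underline{\it Maps of obstacle type.} We say that $U$ is of \emph{obstacle type} if $U=\sqrt\La\,O\nabla u$, where $O\in\R^{k,d}$ satisfies $O^TO=\Id$, and $u\in C^{1,1}(\R^d)$ is a non-zero solution of
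\begin{equation}\label{e:obs}
u\ge0,\qquad \Delta u=\chi_{\{u>0\}}\quad\text{in }\R^d,
\end{equation}
such that $\{u=0\}$ has non-empty interior. Such a $u$ is convex \cite[Theorem 5.1]{PSU}, so $K_U=\{u=0\}$ is convex. Every map of obstacle type is a global minimizer (Lemma \ref{l:cal}).\medskip

It is natural to ask whether every global minimizer with a linear datum is affine or of obstacle type. Our next two theorems show that the answer depends on the dimension.

\begin{theorem}\label{t:2}
Let $U:\R^2\to\R^k$ satisfy $\liminf_{R\to+\infty}R^{-1}\sup_{B_R}|U|<+\infty$. Then $U$ is a global minimizer of $J_\La$ if and only if one of the following holds:
\begin{enumerate}[\rm(i)]
\item $U\equiv0$, or $U(x)=Ax+b$ with $\|A\|_*\ge\sqrt\La$;
\item $U$ is of obstacle type.
\end{enumerate}
In case {\rm(ii)}, $K_U$ is a half-plane, a strip, or the convex region bounded by an ellipse or a parabola.
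\end{theorem}

\begin{theorem}\label{t:3}
For every $k\ge d\ge7$ there is a global minimizer of $J_\La$ which has a linear datum, of rank $6$, and is neither affine nor of obstacle type. More precisely, for $\La=1$ there are a global minimizer $U:\R^6\times\R\to\R^6\times\R$ and a constant $C$ such that
\[
|U(x,y)-(x/6,0)|\le C(1+|y|)^{1/2},\qquad
\{|x|^2\le2|y|-C\}\subset K_U\subset\{|x|^2\le2|y|+C\}.
\]
\end{theorem}

The question remains open when $3\le d\le6$, $\rk A<d$ and $\|A\|_*=\sqrt\La$. In particular, we do not claim that the dimension $7$ is optimal.

\subsection{Applications to the two-phase singular set}
Let $U$ be a minimizer in $D$, and let $\Sigma:=\Sing_2(\partial\Omega_U)$ be the set of points of $\partial\Omega_U\cap D$ at which $\Omega_U$ has density one. By \cite{MTV}, the blow-ups at a point of $\Sigma$ are linear maps $Ax$, whose rank depends only on the point. The same is true of $\|A\|_*$, which is at least $\sqrt\La$ \cite{SVb,SV}. The strata of constant rank are rectifiable, and the blow-up is unique at almost every point of each of them \cite{DESV}. For the scalar and the planar case see \cite{DSV} and \cite{SpV}, and for a survey see \cite{TV}. Whether $\Sigma$ lies in a regular hypersurface is listed as unknown in \cite{SVb}. The estimates behind Theorem \ref{t:1} answer this question.

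\begin{theorem}\label{t:4}
The blow-up of $U$ is unique at every point of $\Sigma$. More precisely, there is a continuous map $A:\Sigma\to\R^{k,d}$ such that
\begin{equation}\label{e:exp}
U(x')=A(x)(x'-x)+o(|x'-x|)\quad\text{as }x'\to x,
\end{equation}
locally uniformly with respect to $x\in\Sigma$. Moreover, for every $x_0\in\Sigma$:
\begin{enumerate}[\rm(i)]
\item near $x_0$, the set $\Sigma$ is contained in a $C^1$ manifold of dimension $d-\rk A(x_0)$;
\item if $\|A(x_0)\|_*>\sqrt\La$, then $U$ is harmonic in a neighbourhood of $x_0$.
\end{enumerate}
\end{theorem}

The Alt--Caffarelli--Friedman formula alone does not force uniqueness of blow-ups \cite{AK}. We use it only to obtain a Dini condition on the density of $K_U$. The rotation of the blow-up is then controlled by combining inner and outer variations.

\subsection{Connection with the global obstacle problem}
It was observed in \cite{SV} that $Ax-V_A$ is, up to a constant factor and an isometry, the gradient of a solution of \eqref{e:obs}. In general, the coincidence set of a solution of \eqref{e:obs} as above is a half-space, an ellipsoid, a paraboloid, or a cylinder over one of the last two. This is due to Sakai \cite{Sa} in the plane and to Eberle, Figalli and Weiss \cite{EFW} in full generality, and it gives the last sentence of Theorem \ref{t:2}. Theorem \ref{t:4} is the counterpart of Caffarelli's theorem on the singular set of the obstacle problem \cite{Ca}. Theorem \ref{t:3} shows where the analogy ends: two opposite paraboloids can lie in the zero set of a single global minimizer. This example is of a different nature from the seven-dimensional cone of De Silva and Jerison \cite{DJ}, which has no linear datum.

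\subsection*{Organization of the paper}
Section \ref{s:pre} collects known facts and two calibration lemmas. In Section \ref{s:uni} we prove Theorem \ref{t:1}(i) and Theorem \ref{t:4}. In Section \ref{s:rig} we complete the proof of Theorem \ref{t:1} and prove Theorem \ref{t:2}. Section \ref{s:ex} contains the proof of Theorem \ref{t:3}.

\section{Preliminaries and calibrations}\label{s:pre}

Dividing $U$ by $\sqrt\La$, we assume from now on that $\La=1$. We write $J$, $\Omega$, $K$ for $J_1$, $\Omega_U$, $K_U$. We set
\[
\kappa(x,r):=\frac{|K\cap B_r(x)|}{|B_r|},\qquad
\sigma(x,r):=\frac{\mathcal H^{d-1}(K\cap\partial B_r(x))}{\mathcal H^{d-1}(\partial B_r)},
\]
and omit $x$ when the centre is fixed. For (F1)--(F4) below see \cite{BMPV,MTV17,MTV}, and see \cite{Ve} for the statements on one-phase minimizers.

\begin{enumerate}[(F1)]
\item A minimizer is harmonic in $\Omega$. In a ball $B_r(x)$ of its domain it satisfies $\sup_{B_{r/2}(x)}|\nabla U|\le C(1+r^{-1}\sup_{B_r(x)}|U|)$. If $x\in\overline\Omega$, then $\sup_{B_r(x)}|U|\ge cr$.
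\item A locally bounded sequence of minimizers has a subsequence which converges to a minimizer, locally uniformly and strongly in $H^1_{loc}$. The functions $\chi_\Omega$ converge in $L^1_{loc}$.
\item For $x\in\partial\Omega$ the Weiss energy $r^{-d}J(U,B_r(x))-r^{-d-1}\int_{\partial B_r(x)}|U|^2$ is non-decreasing in $r$, and it is constant only if $U$ is one-homogeneous about $x$. Blow-ups, and blow-downs of Lipschitz global minimizers, are one-homogeneous global minimizers $U_0$, with Weiss energy $|\Omega_{U_0}\cap B_1|$. Such a $U_0$ is either linear or of the form $\xi u$, where $|\xi|=1$ and $u\ge0$ is a one-phase minimizer. In the second case $|\nabla u|\le1$.
\item $\Sigma$ is closed in $D$. If $d=2$, then near each point of $(\partial\Omega\cap D)\setminus\Sigma$ the set $\Omega$ is a smooth domain, $U$ is smooth up to $\partial\Omega$, and $|\nabla U|=1$ on $\partial\Omega$.
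\item If $A\ne0$ and $Ax$ is a global minimizer, then $\|A\|_*\ge1$ \cite[Theorem 1.7]{SV}.
\end{enumerate}

For $x\in K$ and $e\in\R^k$ the functions $v^\pm:=(e\cdot U)^\pm$ are subharmonic. We set
\[
\Phi_e(x,r):=\frac1{r^4}\int_{B_r(x)}\frac{|\nabla v^+(z)|^2}{|z-x|^{d-2}}\,dz\int_{B_r(x)}\frac{|\nabla v^-(z)|^2}{|z-x|^{d-2}}\,dz .
\]
The proof of \cite[Lemma 5.1]{ACF} gives $r\partial_r\Phi_e\ge2(\gamma_++\gamma_--2)\Phi_e$, where $\gamma_\pm$ are the characteristic constants of the sets $\{v^\pm>0\}\cap\partial B_r(x)$. By Friedland and Hayman \cite{FH}, a subset of the sphere of relative measure $m$ has $\gamma\ge2(1-m)$ if $m\ge\frac14$, and $\gamma\ge\frac32+\frac12\log\frac1{4m}\ge2(1-m)$ if $m\le\frac14$. Our two sets have total relative measure at most $1-\sigma(x,r)$, so
\begin{equation}\label{e:acf}
r\,\partial_r\Phi_e(x,r)\ge4\,\sigma(x,r)\,\Phi_e(x,r)\quad\text{for a.e. }r.
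\end{equation}
Along radii for which the rescalings of $U$ converge to a linear map $A$, (F2) gives $\Phi_e\to c_d|A^Te|^4$, with $c_d>0$.

If $h$ is the harmonic replacement of a minimizer $U$ in a ball $B$, then $J(U,B)\le J(h,B)$ yields
\begin{equation}\label{e:harm}
\int_B|\nabla(U-h)|^2\,dx\le|K\cap B|.
\end{equation}
We also use the identity on which \cite{SV} rests. Write $|\curl Z|^2:=\sum_{i<j}(\partial_iZ_j-\partial_jZ_i)^2$. If $O^TO=\Id$ and $\nabla V\in L^2(\R^d,\R^{k,d})$, then
\begin{equation}\label{e:divcurl}
\int_{\R^d}|\nabla V|^2=\int_{\R^d}(\dive O^TV)^2+|\curl O^TV|^2+|(\Id-OO^T)\nabla V|^2 .
\end{equation}
Every $A$ can be written as $A=O\sqrt{A^TA}$ with $O^TO=\Id$, and then $\Tr(O^TA)=\|A\|_*$.

The first lemma has an analogue for the biharmonic Alt--Caffarelli functional in \cite{GM}.

\begin{lemma}\label{l:cal}
Let $Z\in H^1_{loc}(\R^d,\R^d)$ satisfy $\curl Z=0$ and $\dive Z=\chi_{\{Z\ne0\}}$, and let $O^TO=\Id$. Then $OZ$ is a global minimizer. So is every affine map $Ax+b$ with $\|A\|_*\ge1$.
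\end{lemma}

\begin{proof}
Composing a competitor with $O^T$ does not increase $J$, so it suffices to compare $Z$ with fields $X$ with values in $\R^d$. Since $\dive X=0$ a.e.\ on $\{X=0\}$,
\[
|\nabla X|^2+\chi_{\{X\ne0\}}=|\curl X|^2+(\dive X-\chi_{\{X\neq0\}})^2+\Big[2\dive X+\sum_{i,j}\partial_iX_j\partial_jX_i-(\dive X)^2\Big].
\]
The bracket is a null Lagrangian, and the two squares vanish for $X=Z$.

If $U=Ax+b$ and $V\in H^1_0(B,\R^k)$, then $J(U-V,B)-J(U,B)=\int|\nabla V|^2-|\{V=U\}\cap B|$. This is non-negative by \eqref{e:divcurl}, because $\nabla V=A$ a.e.\ on $\{V=U\}\cap B$.
\end{proof}

The next lemma uses a density decay iteration like the one of De Philippis, Hirsch and Nahon \cite{DHN}, who treat large gradients. Identity \eqref{e:divcurl} allows us to run it down to the sharp threshold.

\begin{lemma}\label{l:eps}
If $\|A\|_*>1$, there is $\varepsilon>0$ such that every minimizer $U$ in $B_1$ with $\|\nabla U-A\|_{L^2(B_1)}\le\varepsilon$ is harmonic in $B_{1/2}$.
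\end{lemma}

\begin{proof}
Let $A=O\sqrt{A^TA}$ and $\|A\|_*=1+2\delta$, and fix an integer $N$ with $2^d(1+\delta)^{-2N}\le\frac14$. We use balls centred at a given point of $B_{1/2}$, of radius $r\le\frac12$, and we put $F(r)^2:=\fint_{B_r}|\nabla U-A|^2$.

Let $r_i:=r(1-\frac i{2N})$ and let $h_i$ be the harmonic replacement of $U$ in $B_{r_i}$. Then $\int_{B_{r_i}}|\nabla h_i-A|^2\le|B_r|F(r)^2$. By interior estimates there is $\varepsilon_0>0$ such that $F(r)\le\varepsilon_0$ implies $\dive O^Th_i\ge1+\delta$ in $B_{r_{i+1}}$ for $0\le i<N$. We apply \eqref{e:divcurl} and \eqref{e:harm} to $h_i-U$, extended by zero. Since $\nabla U=0$ a.e.\ on $K$, we obtain $(1+\delta)^2|K\cap B_{r_{i+1}}|\le|K\cap B_{r_i}|$. Hence
\[
F(r)\le\varepsilon_0\quad\Longrightarrow\quad\kappa(r/2)\le\kappa(r)/4 .
\]
Moreover $|A|\sqrt{\kappa(r)}\le F(r)$. As $|\nabla h_0-A|^2$ is subharmonic, \eqref{e:harm} also gives $F(r/2)\le F(r)+2^{d/2}\sqrt{\kappa(r)}$.

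Choose $\varepsilon$ so small that $(1+2^{1+d/2}/|A|)F(\frac12)\le\varepsilon_0$. By induction, $F(2^{-j})\le\varepsilon_0$ and $\kappa(2^{-j})\le4^{1-j}\kappa(\frac12)$ for all $j\ge1$. So $K$ has density zero at every point of $B_{1/2}$. Therefore $|K\cap B_{1/2}|=0$, and \eqref{e:harm} concludes the proof.
\end{proof}

\section{Uniqueness of linear blow-ups and blow-downs}\label{s:uni}

Fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ of integral one, and let $\varphi_r:=r^{-d}\varphi(\cdot/r)$. We define
\[
A_r:=\int\varphi_r\nabla U\,dx,\qquad Z:=U-A_rx,\qquad E(r):=\fint_{B_r}\big(|\nabla Z|^2+r^{-2}|Z|^2\big)\,dx .
\]
The direct bound on $r\frac d{dr}A_r$ is of order $\sqrt{\kappa}$, and a Dini condition on $\kappa$ does not make it integrable. The point of the next lemma is that \eqref{e:drift} contains no square root.

\begin{lemma}\label{l:drift}
Let $\rho\in(0,+\infty]$ and let $U$ be an $L$-Lipschitz minimizer in $B_\rho$ with $U(0)=0$. For $0<r<\rho/2$ and a constant $C=C(d,k,\varphi)$,
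\begin{align}
\Big|r\frac d{dr}\big(A_rA_r^TA_r\big)\Big|&\le CL\big(E(r)+\kappa(r)\big),\label{e:drift}\\
E(r)&\le C\frac{L^2r^2}{\rho^2}+C\sum_{j\in\mathbb Z,\ 2^jr<\rho}2^{-|j|}\kappa(2^jr).\label{e:excess}
\end{align}
\end{lemma}

\begin{proof}
Let $\dot A:=r\frac d{dr}A_r$. We have $r\partial_r\varphi_r=-\dive(x\varphi_r)$, and $x\varphi_r$ is the gradient of a compactly supported function. Integrating by parts,
\begin{equation}\label{e:Adot}
\dot A_{ij}=-\int\nabla U_i\cdot\nabla(x_j\varphi_r)=-\int\nabla Z_i\cdot\nabla(x_j\varphi_r).
\end{equation}
Adding $tU_l\varphi_r$ to the component $U_i$ does not enlarge $\Omega$, so $\int\nabla U_i\cdot\nabla(U_l\varphi_r)=0$. Writing $A_rx=U-Z$, we deduce
\begin{equation}\label{e:outer}
(\dot AA_r^T)_{il}=\int\nabla U_i\cdot\nabla(Z_l\varphi_r)=\int\nabla Z_i\cdot\nabla(Z_l\varphi_r)=O(E(r)).
\end{equation}
Next, for $X\in C_c^\infty(B_r,\R^d)$ the inner variation of $J$ gives
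\[
\int2\sum_{a,b}(\partial_aU\cdot\partial_bU)\,\partial_aX_b-\big(|\nabla U|^2+1-\chi_K\big)\dive X=0 .
\]
We substitute $\nabla U=A_r+\nabla Z$. The terms with constant coefficients integrate to zero. Of the three terms linear in $Z$, two cancel after an integration by parts, and the third is $2\int\nabla Z:\nabla(A_rX)$. Hence
\[
\Big|\int\nabla Z:\nabla(A_rX)\Big|\le C\|\nabla X\|_{L^\infty}\int_{B_r}\big(|\nabla Z|^2+\chi_K\big).
\]
Taking $X=x_j\varphi_re_l$ and using \eqref{e:Adot}, we get $|A_r^T\dot A|\le C(E(r)+\kappa(r))$. Together with \eqref{e:outer} this proves \eqref{e:drift}, because the derivative to be estimated equals $(\dot AA_r^T)A_r+A_r(A_r^T\dot A)^T+A_r(A_r^T\dot A)$.

To prove \eqref{e:excess}, let $t_j:=2^jr$ and let $h_j$ be the harmonic replacement of $U$ in $B_{t_j}$. By \eqref{e:harm} and the Poincar\'e inequality, the harmonic map $g_j:=h_j-h_{j-1}$ satisfies $\fint_{B_{t_{j-1}}}|g_j|^2\le Ct_j^2\kappa(t_j)$. Thus
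\[
|g_j(0)|\le Ct_j\sqrt{\kappa(t_j)},\qquad \sup_{B_r}|D^2g_j|\le Ct_j^{-1}\sqrt{\kappa(t_j)}\quad\text{if }j\ge2 .
\]
Furthermore, $h_j(0)\to0$ as $j\to-\infty$, and $\sup_{B_r}|D^2h_j|\le CL/t_j$ for $j\ge1$. Summing the two telescopic series,
\[
r^{-1}|h_1(0)|+r\sup_{B_r}|D^2h_1|\le CL\frac r\rho+C\sum_{t_j<\rho}2^{-|j|}\sqrt{\kappa(t_j)} .
\]
By \eqref{e:harm} in $B_{2r}$, this proves \eqref{e:excess} with $\nabla h_1(0)$ in place of $A_r$ in the definition of $E$. Since $|A_r-\nabla h_1(0)|^2\le C\fint_{B_r}|\nabla U-\nabla h_1(0)|^2$, \eqref{e:excess} follows.
\end{proof}

By the singular value decomposition, the map $A\mapsto AA^TA$ is injective. It is therefore a homeomorphism of any compact set of matrices onto its image. So convergence of $A_rA_r^TA_r$ implies convergence of $A_r$, and the same holds for uniform convergence with respect to a parameter. We also record that
\begin{equation}\label{e:ks}
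\kappa(r)=d\,r^{-d}\int_0^r\sigma(t)t^{d-1}dt,\qquad\kappa(r)\le C\int_r^{2r}\kappa(t)\frac{dt}t .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:1}(i)]
By (F1), applied in the balls $B_{R_n}$, the map $U$ is globally Lipschitz. If $K=\emptyset$, then $U$ is harmonic, hence affine. Otherwise we may assume that $U(0)=0$.

Choose $e$ with $A^Te\ne0$. Then $\Phi_e(0,r)$ increases to a finite positive limit, and \eqref{e:acf} gives $\int_1^\infty\sigma\,\frac{dr}r<+\infty$. By \eqref{e:ks}, $\int_1^\infty\kappa\,\frac{dr}r<+\infty$ and $\kappa(r)\to0$. By \eqref{e:excess} with $\rho=+\infty$, the same two properties hold for $E$. Then \eqref{e:drift} shows that $A_r$ converges as $r\to+\infty$, necessarily to $A$. Since $E(r)\to0$ and $U$ is Lipschitz, $U(x)=Ax+o(|x|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
Let $x\in\Sigma$. By (F1) the blow-ups at $x$ are non-zero, so $\Phi_e(x,0^+)>0$ for some $e$. From \eqref{e:acf} and \eqref{e:ks},
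\begin{equation}\label{e:dini}
\int_0^t\kappa(x,r)\frac{dr}r\le\int_0^t\sigma(x,r)\frac{dr}r\le\frac14\log\frac{\Phi_e(x,t)}{\Phi_e(x,0^+)} .
\end{equation}
We apply Lemma \ref{l:drift} with centre $x$. It shows that $E(r)\to0$, that $\int_0^tE\,\frac{dr}r<+\infty$, and that $A_r$ has a limit $A(x)$ as $r\to0$. This gives \eqref{e:exp} at the point $x$. Claim (ii) now follows from (F2) and Lemma \ref{l:eps}.

We claim that $x\mapsto A(x)A(x)^T$ is continuous on $\Sigma$. At a point $x_0$ with $\|A(x_0)\|_*>1$ this follows from (ii). By (F5) the only other case is $\|A(x_0)\|_*=1$. Let $x_n\to x_0$ in $\Sigma$, with $A(x_n)\to B$. The function $\Phi_e(x,0^+)=c_d|A(x)^Te|^4$ is a monotone limit from above of continuous functions of $x$, so it is upper semicontinuous. As $e$ is arbitrary, $BB^T\le A(x_0)A(x_0)^T$. Hence each singular value of $B$ is at most the corresponding one of $A(x_0)$. But $\|B\|_*\ge1$ by (F5), so the singular values coincide. The non-negative matrix $A(x_0)A(x_0)^T-BB^T$ then has zero trace, and the claim follows.

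Now fix $x_0\in\Sigma$ and $e$ with $A(x_0)^Te\neq0$. On a compact neighbourhood $\Sigma'$ of $x_0$ in $\Sigma$, the function $\Phi_e(\cdot,0^+)$ is continuous and positive. By Dini's theorem, the right-hand side of \eqref{e:dini} tends to zero uniformly on $\Sigma'$ as $t\to0$. By \eqref{e:ks} and Lemma \ref{l:drift}, the limits $E(r)\to0$ and $A_r\to A(x)$ are uniform on $\Sigma'$. Thus $A$ is continuous and \eqref{e:exp} is uniform on $\Sigma'$.

In particular $A(x)(x'-x)=o(|x'-x|)$ uniformly for $x,x'\in\Sigma'$. Whitney's extension theorem gives $G\in C^1(\R^d,\R^k)$ with $G=0$ and $\nabla G=A$ on $\Sigma'$. Claim (i) follows from the implicit function theorem, applied to $\rk A(x_0)$ components of $G$ whose gradients at $x_0$ are independent.
\end{proof}

\section{Rigidity}\label{s:rig}

\begin{proof}[Proof of Theorem \ref{t:1}(ii) and (iii)]
By (F2) and (F5), $\|A\|_*\ge1$. If the inequality is strict, Lemma \ref{l:eps} applies to $R_n^{-1}U(R_n\cdot)$ for large $n$. Then $U$ is harmonic and Lipschitz in $\R^d$, hence affine. This proves (ii).

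Let $U$ be non-affine, so that $\|A\|_*=1$ and, by \eqref{e:harm}, $|K|>0$. If $\rk A=d$, then $K$ is bounded by (i). Assume conversely that $|K|<+\infty$, and let $V:=Ax-U$. By (i), the harmonic replacements $h_R$ of $U$ in $B_R$ satisfy $\nabla h_R\to A$ locally uniformly. So \eqref{e:harm} gives $\int_{\R^d}|\nabla V|^2\le|K|$. Write $A=O\sqrt{A^TA}$ and $Z:=O^TV$. Since $\dive Z=1$ a.e.\ on $K$, \eqref{e:divcurl} forces
\begin{equation}\label{e:eq}
\dive Z=\chi_K,\qquad\curl Z=0,\qquad(\Id-OO^T)\nabla V=0,\qquad\int_{\R^d}|\nabla V|^2=|K|.
\end{equation}
Suppose that $Ae=0$ for a unit vector $e$. Then $O(\Id-2e\otimes e)$ is another admissible choice of $O$, so $Z-2(Z\cdot e)e$ also satisfies the first two equations. By subtraction, $(Z\cdot e)e$ has zero curl and zero divergence, which means that $Z\cdot e$ is constant. Thus $\partial_eZ=\nabla(Z\cdot e)=0$, and $\chi_K$ is invariant in the direction $e$. This contradicts $0<|K|<+\infty$. Hence $\rk A=d$ and $K$ is bounded.

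Let $N_K$ be the Newtonian potential of $K$, so that $-\Delta N_K=\chi_K$. By \eqref{e:eq} and \eqref{e:divcurl}, $V+O\nabla N_K$ is constant, that is, $U=Ax+b+O\nabla N_K$. As $U$ vanishes somewhere, $b$ lies in the range of $O$, which is the range of $A$. After a translation and a rescaling we may assume that $b=0$ and $|K|=1$. Then $V=-O\nabla N_K$ is bounded and $O(|x|^{1-d})$ at infinity. So it is admissible in \eqref{e:SV}, and its energy is $1=\|A\|_*^2$. The uniqueness theorem of \cite{SV} gives $V=V_A$.
\end{proof}

For the planar classification we need the vectorial form of the stability inequality of Caffarelli, Jerison and Kenig \cite{CJK}. Let $U$ be a global minimizer in $\R^2$ with $\Sigma=\emptyset$. Let $\delta$ be a smooth function, positive exactly in $\Omega$ and negative outside $\overline\Omega$, which equals the signed distance near $\partial\Omega$. On $\partial\Omega$ we put $\nu:=\nabla\delta$, $H:=\Delta\delta$ and $\xi:=\partial_\nu U$. By (F4) and the harmonicity of $U$,
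\begin{equation}\label{e:bd}
|\xi|=1,\qquad\partial_{\nu\nu}U=-H\xi,\qquad\partial_\nu|\nabla U|^2=-2H\qquad\text{on }\partial\Omega .
\end{equation}

\begin{lemma}\label{l:stab}
If $Z\in C_c^\infty(\overline\Omega,\R^k)$ is parallel to $\xi$ on $\partial\Omega$, then $\int_{\partial\Omega}H|Z|^2\le\int_\Omega|\nabla Z|^2$.
\end{lemma}

\begin{proof}
We can write $U=\delta^+\Xi$ and $Z=\zeta\Xi+\delta\Theta$, where $\Xi,\zeta,\Theta$ are smooth in $\R^2$, the functions $\zeta$ and $\Theta$ have compact support, and $\zeta$ is supported near $\partial\Omega$. On $\partial\Omega$ we have $\Xi=\xi$ and $\partial_\nu\Xi=-\frac H2\xi$.

Consider the competitor $U_t:=(\delta+t\zeta)^+(\Xi+t\Theta)$. On $\{\delta+t\zeta>0\}$ it equals the smooth map $\widetilde U_t:=\delta\Xi+tZ+t^2\zeta\Theta$. Integrating by parts,
\[
\int_\Omega\big(|\nabla\widetilde U_t|^2-|\nabla U|^2\big)=-2t\int_{\partial\Omega}\zeta+t^2\int_\Omega|\nabla Z|^2-2t^2\int_{\partial\Omega}\zeta\,\xi\cdot\Theta+O(t^3).
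\]
It remains to integrate $|\nabla\widetilde U_t|^2+1$ over the layer between $\partial\Omega$ and $\{\delta+t\zeta=0\}$. Its signed thickness is $t\zeta-t^2\zeta\partial_\nu\zeta+O(t^3)$. In normal coordinates the Jacobian is $1+H\delta$, and by \eqref{e:bd}
\[
\big(|\nabla\widetilde U_t|^2+1\big)(1+H\delta)=2+2t\,\xi\cdot\partial_\nu Z+O(t^2),\qquad
\xi\cdot\partial_\nu Z=\partial_\nu\zeta-\tfrac H2\zeta+\xi\cdot\Theta .
\]
Adding the two contributions, the change of $J$ is $t^2\big(\int_\Omega|\nabla Z|^2-\int_{\partial\Omega}H\zeta^2\big)+O(t^3)$. It is non-negative by minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
The maps in (i) and (ii) are global minimizers by Lemma \ref{l:cal}. Conversely, let $U\not\equiv0$ be a global minimizer with the stated growth. By (F1) it is Lipschitz and has a non-zero blow-down $U_\infty$. If $U$ is affine, (i) follows from (F5). So we assume that $U$ is not affine, and we translate it so that $0\in\partial\Omega$.\medskip

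\noindent\emph{Step 1: reductions.} At a point of $\Sigma$ the Weiss energy would tend to $|B_1|$ as $r\to0$, while its limit at infinity is at most $|B_1|$. By (F3), $U$ would be homogeneous about that point, hence affine. Therefore $\Sigma=\emptyset$.

We claim that the values of $U$ lie in a two-dimensional subspace. If $U_\infty$ is linear of rank two, this follows from Theorem \ref{t:1}(iii). Otherwise, by (F3), the values of $U_\infty$ lie on a line. For $e$ orthogonal to this line, $\Phi_e(0,r)\to0$ as $r\to+\infty$. Hence $\Phi_e\equiv0$, and $e\cdot U$ does not change sign. A vector space of functions none of which changes sign has dimension at most one. This proves the claim, and we may take $k=2$.\medskip

\noindent\emph{Step 2: two holomorphic functions.} We identify $\R^2$ with $\mathbb C$ and define
\[
P:=2\partial_zU=\dive U+i(\partial_1U_2-\partial_2U_1),\qquad Q:=2\partial_z\overline U .
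\]
These functions are bounded and holomorphic in $\Omega$, and $2|\nabla U|^2=|P|^2+|Q|^2$. On $\partial\Omega$ we have $P=\xi\bar\nu$ and $Q=\bar\xi\bar\nu$. So $(|P|-1)^+$, extended by zero to $K$, is bounded and subharmonic in the plane, and therefore vanishes. The same holds for $Q$. Thus $|P|,|Q|\le1$.

Let $\eta\in C_c^\infty(\R^2)$. Since $P\overline Q=\xi^2$ on $\partial\Omega$, the fields $\frac\eta2(1+P\overline Q)$ and $\frac{i\eta}2(1-P\overline Q)$ have boundary values $\eta\,\xi\operatorname{Re}\xi$ and $\eta\,\xi\operatorname{Im}\xi$. Applying Lemma \ref{l:stab} to both and adding, we obtain
\begin{equation}\label{e:s1}
2\int_{\partial\Omega}H\eta^2\le\int_\Omega|\nabla\eta|^2+|\nabla(\eta P\overline Q)|^2 .
\end{equation}
On the other hand, \eqref{e:bd} and the divergence theorem give
\begin{equation}\label{e:s2}
2\int_{\partial\Omega}H\eta^2=\int_\Omega\eta^2\big(|\nabla P|^2+|\nabla Q|^2\big)+\eta\nabla\eta\cdot\nabla\big(|P|^2+|Q|^2\big).
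\end{equation}
By holomorphy, $|\nabla(P\overline Q)|^2=|Q|^2|\nabla P|^2+|P|^2|\nabla Q|^2$. Set
\[
\mathcal D:=(1-|Q|^2)|\nabla P|^2+(1-|P|^2)|\nabla Q|^2\ge0,\qquad\Pi:=(1-|P|^2)(1-|Q|^2).
\]
Then $|\nabla\Pi|^2\le8\mathcal D$, and \eqref{e:s1} and \eqref{e:s2} yield
\[
\int_\Omega\eta^2\mathcal D\le\int_\Omega2|\nabla\eta|^2+\eta\nabla\eta\cdot\nabla\Pi\le6\int_\Omega|\nabla\eta|^2+\frac12\int_\Omega\eta^2\mathcal D .
\]
Using logarithmic cut-off functions, we conclude that $\mathcal D\equiv0$.\medskip

\noindent\emph{Step 3: conclusion.} Let $\Omega'$ be a component of $\Omega$. By Step 2, one of $P$ and $Q$ is constant in $\Omega'$, and it has modulus one because $\partial\Omega'\ne\emptyset$. After an orthogonal transformation of the target, $P\equiv1$ in $\Omega'$. The Lipschitz field $U\chi_{\Omega'}$ then has zero curl, so it equals $\nabla u$ with $\Delta u=\chi_{\Omega'}$. In $\Omega'$ the eigenvalues of $D^2u$ are $\frac12(1\pm|Q|)\ge0$, so $u$ is convex. Hence $\R^2\setminus\Omega'=\{\nabla u=0\}$ is the convex set of its minimum points, and $u-\min u$ solves \eqref{e:obs}. If $\Omega$ is connected, $U$ is therefore of obstacle type.

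Otherwise, each component has convex complement, so it is a union of open half-planes. Disjoint half-planes are parallel and opposite, so there are exactly two components and both are half-planes. Up to a rigid motion, $U=\xi_+(x_1-a)^++\xi_-(-x_1-a)^+$ with $a>0$ and $|\xi_\pm|=1$. The blow-down of $U$ is harmonic by \eqref{e:harm}, so $\xi_-=-\xi_+$. Thus $U$ is of obstacle type, with $u=\frac12\big((|x_1|-a)^+\big)^2$.
\end{proof}

\section{Construction of a minimizer with non-convex zero set}\label{s:ex}

It suffices to prove Theorem \ref{t:3} for $d=k=7$. Indeed, by Fubini's theorem, minimality is preserved when dummy variables and zero components are added. Moreover, the inclusions in the statement show that $K$ is not convex, so $U$ is neither affine nor of obstacle type.

We write points as $(x,y)\in\R^6\times\R$, with $r:=|x|$ and $s:=r^2$. Let $\mathcal E$ be the class of maps
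\[
U=\big(w(r,y)\,x/r,\ f(r,y)\big),\qquad w,f\ge0 .
\]
On $\mathcal E$ the integrand of $J$ is $|\nabla w|^2+5w^2/r^2+|\nabla f|^2+\chi_{\{(w,f)\ne0\}}$. Hence, if $\wedge$ and $\vee$ denote the componentwise minimum and maximum of the pairs $(w,f)$,
\begin{equation}\label{e:lattice}
J(U\wedge U')+J(U\vee U')\le J(U)+J(U').
\end{equation}
Away from the axis, $U\in\mathcal E$ is harmonic if and only if $f$ is harmonic in $\R^6\times\R$ and $w/r$, viewed as a function of $(r,y)$, is harmonic in $\R^8\times\R$.

We minimize below two opposite paraboloids and use a family of barriers to keep the zero set from spreading. Barriers were used to prove minimality in \cite{DJ}. The use of Hardy's inequality in the next lemma is inspired by the Ginzburg--Landau result of \cite{INSZ}.

\begin{lemma}\label{l:sym}
Let $B\subset\R^7$ be a ball centred at the origin, and let $U\in H^1(B,\R^7)$ have the trace of a map in $\mathcal E$. Then there is $U'\in\mathcal E$ with the same trace and $J(U',B)\le J(U,B)$.
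\end{lemma}

\begin{proof}
Write $U=(W,f)$ and $W=a\omega+T$, where $\omega=x/r$ and $T\perp\omega$. On each sphere $\{r,y\text{ fixed}\}$, with derivatives taken on $\mathbb S^5$,
\[
|\nabla_\omega W|^2=|\nabla_\omega a-T|^2+|a\Id+\nabla_\omega^{\rm cov}T|^2\ge|\nabla_\omega a-T|^2+5a^2+2a\dive_\omega T .
\]
Integrating by parts,
\[
\int_{\mathbb S^5}|\nabla_\omega W|^2\ge\int_{\mathbb S^5}5a^2+|\nabla_\omega a|^2-4\nabla_\omega a\cdot T+|T|^2\ge\int_{\mathbb S^5}5a^2-3|T|^2 .
\]
Since $T\in H^1_0(B)$, Hardy's inequality in $\R^6$ gives $\int_B|\partial_rT|^2\ge4\int_B|T|^2/r^2$. Therefore
\[
J(U,B)\ge\int_Ba_r^2+a_y^2+\frac{5a^2}{r^2}+f_r^2+f_y^2+\chi_{\{(a,f)\ne0\}}=\fint_{\mathbb S^5}J(U^\omega,B)\,d\omega,
\]
where $U^\omega\in\mathcal E$ corresponds to the pair $(|a(r\omega,y)|,|f(r\omega,y)|)$. For almost every $\omega$, the map $U^\omega$ has the required trace. We take $U'=U^\omega$ for a suitable $\omega$.
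\end{proof}

\noindent\underline{\it The two paraboloids.} Let $M\ge1$ be a constant, to be fixed in Lemma \ref{l:bar}. We put
\[
y_\pm:=\pm y-M-1,\qquad R_\pm:=\sqrt{r^2+y_\pm^2},\qquad t_\pm:=R_\pm-y_\pm,
\]
\[
U_\pm:=\Big(\frac x6\,(1-t_\pm^{-3})^+,\ \frac14\,(1-t_\pm^{-2})^+\Big)\in\mathcal E .
\]
These maps are Lipschitz, and their zero sets are $\{t_\pm\le1\}=\{s\le1+2y_\pm\}$. Write $U_+=(W,f)$ and drop the subscript. We have $\nabla_xt=x/R$, $\partial_yt=-t/R$ and $r^2+t^2=2Rt$. So in $\{t>1\}$
\[
\partial_yW=-\frac{x}{2Rt^3}=-\nabla_xf,\qquad\dive_xW-\partial_yf=1-t^{-3}+\frac{r^2+t^2}{2Rt^4}=1 .
\]
Lemma \ref{l:cal} applies to $(W,-f)$. Hence $U_+$, and by symmetry $U_-$, is a global minimizer. In particular, for $j=2,3$ the function $t_\pm^{-j}$ is harmonic on $\{t_\pm>1\}$ in $\R^{2j+2}\times\R$.\medskip

\noindent\underline{\it The barriers.} For $\ell\ge2M$ we define
\[
Y:=\sqrt{y^2+\ell^2},\qquad S(y):=2\sqrt{(Y-M)^2+\sqrt Y},\qquad\mathcal T_\ell:=\{s\le S(y)\}.
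\]
Note that $Y\le2(Y-M)\le S\le2Y$. The tubes $\mathcal T_\ell$ increase continuously with $\ell$ and exhaust the space. Their interiors contain the sets $\{t_\pm\le1\}$.

\begin{lemma}\label{l:bar}
There are $M$, $\ell_0$ and $c$ with the following property. For $\ell\ge\ell_0$ and $j=2,3$ there is a function $G_j(r,y)$, smooth on $\{s\ge S\}$ and harmonic on $\{s>S\}\subset\R^{2j+2}\times\R$, such that:
\begin{enumerate}[\rm(i)]
\item $G_j=1$ on $\{s=S\}$, while $|G_j-(S/s)^j|\le c/s$ and $G_j\ge t_\pm^{-j}$ on $\{s\ge S\}$;
\item on $\partial\mathcal T_\ell$, the outer normal derivatives $p_1$ and $p_2$ of $\frac r6(1-G_3)$ and $\frac14(1-G_2)$ are positive, and $p_1^2+p_2^2>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants below, including those in $O(\cdot)$, are absolute, provided $\ell$ exceeds $2M$ and an absolute constant. Put
\[
\theta:=\ell^2/Y^2=1-Y'^2,\qquad\tau:=\theta+Y^{-3/2}.
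\]
Then $Y''=\theta/Y$, and $|Y^{(i)}|\le c\theta Y^{1-i}$ for $2\le i\le4$. As a function of $Y\ge2M$, the difference $S-2(Y-M)$ has $i$-th derivative $O(Y^{-1/2-i})$. Hence
\begin{equation}\label{e:symb}
|S'^2-4|+\sum_{i=2}^4Y^{i-1}|S^{(i)}|\le c\tau .
\end{equation}
From $S^2=4(Y^2-2MY+M^2+\sqrt Y)$ we also compute
\begin{equation}\label{e:slack}
8-(S^2)''=\frac{8M\theta}Y+\frac{1-3\theta}{Y^{3/2}}\ge\frac{4M\theta}Y+\frac1{Y^{3/2}} .
\end{equation}

\noindent\emph{Step 1: approximate solutions.} Let
\[
b:=\frac{(S^3)''}8-3=3(S-1)+S\beta,\qquad\text{where}\quad\beta:=\frac34(S'^2-4)+\frac38SS''.
\]
By \eqref{e:symb}, $|\beta^{(i)}|\le c\tau Y^{-i}$ for $i\le2$. Consider the functions
\[
G_2^0:=\frac{S^2+2(s-S)}{s^2},\qquad G_3^0:=\frac{S^3+b\,(s-S)}{s^3},
\]
which equal $1$ on $\{s=S\}$. In $\R^N$ we have $\Delta s^{-m}=2m(2m+2-N)s^{-m-1}$. So, in $\R^6\times\R$ and $\R^8\times\R$ respectively,
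\[
\Delta G_2^0=\frac{(S^2)''-8-2S''}{s^2},\qquad\Delta G_3^0=\frac{24-(bS)''}{s^3}+\frac{b''}{s^2}.
\]
By \eqref{e:symb}, $(S^2)''=8+O(\tau)$, $(bS)''=24+O(\tau)$ and $b''=O(\tau/Y)$. Therefore
\begin{equation}\label{e:err}
|\Delta G_j^0|\le c\,\tau Y^{2-j}s^{-2}\quad\text{on }\{s\ge S\}.
\end{equation}

\noindent\emph{Step 2: exact solutions.} Let $\chi$ be a fixed smooth function of $s/Y^2$, with values in $[0,1]$, equal to $1$ for $s\le Y^2$ and to $0$ for $s\ge2Y^2$. Set
\[
\mathcal B:=c_1\chi\,\tau Y^{2-j}s^{-1}+c_2(s+Y^2)^{-j/2}.
\]
We claim that $-\Delta\mathcal B\ge|\Delta(\chi G_j^0)|$ on $\{s>S\}$ for suitable $c_1$ and $c_2$. Since $|(\tau Y^{2-j})''|\le c\tau Y^{-j}$, there is $c_0\in(0,1)$ such that
\[
-\Delta(\tau Y^{2-j}s^{-1})\ge\tau Y^{2-j}s^{-2}\quad\text{for }s\le c_0Y^2.
\]
By \eqref{e:err}, this determines $c_1$. For $c_0Y^2\le s\le2Y^2$, the Laplacians of $\chi G_j^0$ and of the first term of $\mathcal B$ are $O(Y^{-j-2})$. For $s\ge2Y^2$ they vanish. Finally, $s+Y^2=|(x,y)|^2+\ell^2$, so everywhere
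\[
-\Delta(s+Y^2)^{-j/2}\ge j(j+1)(s+Y^2)^{-j/2-1}.
\]
This determines $c_2$ and proves the claim.

We solve the Dirichlet problem with datum $\chi G_j^0$ in the intersection of $\{s>S\}$ with large balls, and pass to the limit. We obtain a harmonic function $G_j(r,y)$, equal to $1$ on $\{s=S\}$, with $|G_j-\chi G_j^0|\le\mathcal B$. Both $\mathcal B$ and $|\chi G_j^0-(S/s)^j|$ are at most $c/s$, which gives the first estimate in (i). Moreover,
\[
t_\pm^{-1}=\frac{R_\pm+y_\pm}s\le\frac Ss+\frac1r,\qquad\text{so}\qquad t_\pm^{-j}\le G_j+\frac cr .
\]
On $\{s=S\}$ we have $t_\pm^{-j}<1=G_j$, and $r\to+\infty$ at infinity in $\{s\ge S\}$. The maximum principle completes the proof of (i).

Near a point of $\{s=S\}$, the boundary is uniformly $C^2$ at scale $\sqrt S$, and $\mathcal B\le c(\tau Y^{1-j}+Y^{-j})$. The boundary gradient estimate at that scale and \eqref{e:err} give
\begin{equation}\label{e:grad}
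|\nabla(G_j-G_j^0)|\le c\,S^{-1/2}\big(\tau Y^{1-j}+Y^{-j}\big)\quad\text{on }\{s=S\}.
\end{equation}

\noindent\emph{Step 3: the boundary inequality.} Let $q:=1/S$ and $\alpha:=(S'^2-4)/4$. On $\{s=S\}$,
\[
|\nabla G_j^0|^2=(4S+S'^2)(\partial_sG_j^0)^2,\qquad-S\partial_sG_2^0=2(1-q),\qquad-S\partial_sG_3^0=3\Big(1-q+q^2-\frac{q\beta}3\Big).
\]
Together with \eqref{e:grad}, this shows that $p_1,p_2>0$. It also gives
\[
\frac S{36}|\nabla G_3^0|^2+\frac1{16}|\nabla G_2^0|^2=(1+q+q\alpha)\Big[\Big(1-q+q^2-\frac{q\beta}3\Big)^2+q(1-q)^2\Big].
\]
For $\alpha=\beta=0$ the right-hand side is exactly $1+q^5$. In general it is $1+q^5+q(\alpha-\frac23\beta)+O(\tau q^2)$, and $\alpha-\frac23\beta=\frac18(8-(S^2)'')$. By \eqref{e:grad}, replacing $G_j^0$ with $G_j$ produces an error $O(\tau Y^{-2}+Y^{-3})$. Using \eqref{e:slack} and $S\le2Y$, we obtain
\[
p_1^2+p_2^2\ge1+\frac{M\theta}{4Y^2}+\frac1{16\,Y^{5/2}}-c\Big(\frac\theta{Y^2}+\frac1{Y^3}\Big).
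\]
We first fix $M\ge4c$. Then (ii) holds for all sufficiently large $\ell$, because $Y\ge\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
For $\rho>0$ we minimize $J(\cdot,B_\rho)$ in $\mathcal E$, with the Lipschitz boundary datum $U_+\wedge U_-$. By the direct method a solution $U^\rho$ exists, and by Lemma \ref{l:sym} it minimizes $J$ among all maps with this trace. Since $U_+$ is a minimizer, \eqref{e:lattice} shows that $U^\rho\wedge U_+$ is again a solution. The same holds for $U_-$. So we may assume that
\begin{equation}\label{e:upper}
U^\rho=U^\rho\wedge U_+\wedge U_- .
\end{equation}
Comparison with harmonic replacements in $B_t(z)\cap B_\rho$ and Morrey's lemma show, in the standard way, that $U^\rho$ is continuous on $\overline B_\rho$. Let $(w,f)$ be the pair corresponding to $U^\rho$, and let $K^\rho\subset\overline B_\rho$ be its zero set.

Let $\ell$ be the smallest number in $[\ell_0,+\infty)$ such that $K^\rho\subset\mathcal T_\ell$. Then $U^\rho$ is harmonic in $B_\rho\setminus\mathcal T_\ell$, and we claim that
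\begin{equation}\label{e:lower}
w\ge\frac r6(1-G_3),\qquad f\ge\frac14(1-G_2)\qquad\text{in }B_\rho\setminus\mathcal T_\ell .
\end{equation}
These inequalities hold on $\partial\mathcal T_\ell$ because $w,f\ge0$, and on $\partial B_\rho$ by Lemma \ref{l:bar}(i). So \eqref{e:lower} follows from the maximum principle, applied to $w/r$ in $\R^9$ and to $f$ in $\R^7$.

Suppose that $\ell>\ell_0$. Then there is a point $X_0\in K^\rho\cap\partial\mathcal T_\ell$. It is not on $\partial B_\rho$, since the boundary datum vanishes only in the interior of $\mathcal T_\ell$. Let $\nu$ be the outer normal to $\mathcal T_\ell$ at $X_0$, and let $U_0$ be a blow-up of $U^\rho$ at $X_0$. By \eqref{e:lower} and Lemma \ref{l:bar}(ii),
\[
|U_0(\nu)|^2\ge p_1^2+p_2^2>1,
\]
and the last component of $U_0$ is non-negative and not identically zero. So $U_0$ is not linear. But then (F3) gives $|U_0(\nu)|\le1$, a contradiction. Hence $\ell=\ell_0$ for every $\rho$.

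By \eqref{e:upper} and (F2), along a sequence $\rho\to+\infty$ the maps $U^\rho$ converge to a global minimizer $U\in\mathcal E$. It satisfies \eqref{e:upper}, and it satisfies \eqref{e:lower} in $\R^7\setminus\mathcal T_{\ell_0}$. On this connected set $f$ is harmonic and non-negative. It is not identically zero by \eqref{e:lower} and Lemma \ref{l:bar}(i), so it is positive. Therefore
\[
\{s\le2|y|-2M-1\}\subset K_U\subset\mathcal T_{\ell_0}\subset\{s\le2|y|+2\ell_0\}.
\]
Finally, $0\le f\le\frac14$ and $0\le w\le r/6$ by \eqref{e:upper}. In $\mathcal T_{\ell_0}$ we have $r\le\sqrt S$. Outside it, $r/6-w\le rG_3/6\le c\sqrt S$ by Lemma \ref{l:bar}(i). Thus $|U-(x/6,0)|\le C(1+|y|)^{1/2}$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} M.~Allen and D.~Kriventsov, \emph{A spiral interface with positive Alt--Caffarelli--Friedman limit at the origin}, Anal. PDE 13 (2020).

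\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli and A.~Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984), 431--461.

\bibitem{BMPV} D.~Bucur, D.~Mazzoleni, A.~Pratelli and B.~Velichkov, \emph{Lipschitz regularity of the eigenfunctions on optimal domains}, Arch. Ration. Mech. Anal. 216 (2015), 117--151.

\bibitem{Ca} L.~A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CJK} L.~A. Caffarelli, D.~Jerison and C.~E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004), 83--97.

\bibitem{DESV} G.~De Philippis, M.~Engelstein, L.~Spolaor and B.~Velichkov, \emph{Rectifiability and almost everywhere uniqueness of the blow-up for the vectorial Bernoulli free boundaries}, arXiv:2107.12485.

\bibitem{DHN} G.~De Philippis, J.~Hirsch and M.~Nahon, \emph{Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}, arXiv:2609.12180.

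\bibitem{DSV} G.~De Philippis, L.~Spolaor and B.~Velichkov, \emph{Regularity of the free boundary for the two-phase Bernoulli problem}, Invent. Math. 225 (2021), 347--394.

\bibitem{DJ} D.~De Silva and D.~Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009), 1--21.

\bibitem{EFW} S.~Eberle, A.~Figalli and G.~S. Weiss, \emph{Complete classification of global solutions to the obstacle problem}, Ann. of Math. (2) 201 (2025), 167--224.

\bibitem{FH} S.~Friedland and W.~K. Hayman, \emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, Comment. Math. Helv. 51 (1976), 133--161.

\bibitem{GM} H.-C. Grunau and M.~M\"uller, \emph{Global minimizers for a two-sided biharmonic Alt--Caffarelli problem}, arXiv:2601.10297.

\bibitem{INSZ} R.~Ignat, L.~Nguyen, V.~Slastikov and A.~Zarnescu, \emph{Uniqueness of degree-one Ginzburg--Landau vortex in the unit ball in dimensions $N\ge7$}, C. R. Math. Acad. Sci. Paris 356 (2018), 922--926.

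\bibitem{MTV17} D.~Mazzoleni, S.~Terracini and B.~Velichkov, \emph{Regularity of the optimal sets for some spectral functionals}, Geom. Funct. Anal. 27 (2017), 373--426.

\bibitem{MTV} D.~Mazzoleni, S.~Terracini and B.~Velichkov, \emph{Regularity of the free boundary for the vectorial Bernoulli problem}, Anal. PDE 13 (2020), 741--764.

\bibitem{PSU} A.~Petrosyan, H.~Shahgholian and N.~Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, Grad. Stud. Math. 136, Amer. Math. Soc., 2012.

\bibitem{Sa} M.~Sakai, \emph{Null quadrature domains}, J. Analyse Math. 40 (1981), 144--154.

\bibitem{SVb} G.~Siclari and B.~Velichkov, \emph{On the blow-up of the vectorial Bernoulli free boundary problem}, arXiv:2602.00741.

\bibitem{SV} G.~Siclari and B.~Velichkov, \emph{A rigidity result for a global vectorial free boundary problem with a linear datum}, arXiv:2609.34747.

\bibitem{SpV} L.~Spolaor and B.~Velichkov, \emph{An epiperimetric inequality for the regularity of some free boundary problems: the 2-dimensional case}, Comm. Pure Appl. Math. 72 (2019), 375--421.

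\bibitem{TV} G.~Tortone and B.~Velichkov, \emph{Vectorial Bernoulli problems and free boundary systems}, Matematica 5 (2026), Paper No. 16.

\bibitem{Ve} B.~Velichkov, \emph{Regularity of the one-phase free boundaries}, Lect. Notes Unione Mat. Ital. 28, Springer, 2023.

\end{thebibliography}
\end{document}
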